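# The cutoff profile of the lamplighter walk on the two dimensional torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d_n(t)$ be the total variation distance to equilibrium of the lamplighter walk over $(\mathbb Z/n\mathbb Z)^2$, and let $Z$ be the total mass of the critical Gaussian multiplicative chaos of the torus. We show that, for some constant $\kappa_\star\in(0,\infty)$,
$$d_n\Big(\tfrac2\pi n^2\log n\,\big(2\log n-2\log\log n+s\big)\Big)\longrightarrow 1-E\exp\big(-\kappa_\star Ze^{-s}\big).$$
The lamps therefore mix $\log\log n$ windows before the torus is covered.

## 1. Introduction

Put a lamp at each vertex of $\mathbb T_n=(\mathbb Z/n\mathbb Z)^2$ and write $L=\log n$. Initially all lamps are off. A lamplighter performs a rate one simple random walk $S_t$ from the origin, and each jump resets the lamps at both ends of the edge by independent fair coins. Let $\eta_t$ be the lamp configuration, and let $d_n(t)$ be the total variation distance between the law of $(\eta_t,S_t)$ and the uniform law.

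Peres and Revelle [PR] showed that $d_n$ falls from $1$ to $0$ at time $(1+o(1))\frac4\pi n^2L^2$. To first order this is the cover time $\mathcal C_n$ of $\mathbb T_n$ [DPRZ1]. The cover time is now known far more precisely. Zhou [Z] proved that for some $\kappa\in(0,\infty)$ and every $s$,
$$P\Big(\mathcal C_n\le \tfrac2\pi n^2L\,(2L-\log L+s)\Big)\longrightarrow E\exp(-\kappa Ze^{-s}).\tag{1.1}$$
Here $Z\in(0,\infty)$ is the total mass of the critical multiplicative chaos of the zero-average Gaussian free field on the unit torus.

We obtain the same precision for the lamplighter, and the second order term turns out to be different. Set
$$t_n(s)=\tfrac2\pi n^2L\,(2L-2\log L+s).\tag{1.2}$$

**Theorem 1.1.** *There is a constant $\kappa_\star\in(0,\infty)$ such that for every $s\in\mathbb R$,*
$$\lim_{n\to\infty}d_n(t_n(s))=1-E\exp(-\kappa_\star Ze^{-s}).$$

In particular, for each $\varepsilon\in(0,1)$ there is a finite $s_\varepsilon$ such that
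$$t_{\rm mix}(\varepsilon)=\tfrac4\pi n^2\log n\,(\log n-\log\log n)+\tfrac2\pi n^2\log n\,(s_\varepsilon+o(1)).$$

In fact we identify the obstruction to mixing. Let $U_t$ be the set of sites not visited by time $t$. Let $M_n(t)$ be the largest number of sites of $U_t$ in a disc of radius $\sqrt n$.

**Theorem 1.2.** *There is a constant $c_1\in(0,\infty)$ such that for all $s\in\mathbb R$ and $x>0$,*
$$\lim_{n\to\infty}P\big(M_n(t_n(s))<xL\big)=E\exp\Big(-\frac{\kappa Ze^{-s}}{2c_1x}\Big).$$

**Theorem 1.3.** *There is a constant $\theta\in(0,1]$ such that for every $s\in\mathbb R$,*
$$d_n(t_n(s))-P\big(M_n(t_n(s))\ge 2L/\theta\big)\longrightarrow0 .$$

Theorem 1.1 follows, with $\kappa_\star=\theta\kappa/(4c_1)$.

The mechanism is as follows. Unvisited sites come in small clusters. A cluster of $M$ sites makes the lamps around it about $e^{\theta M}$ times more likely than under the uniform law. It can be detected only if this factor beats the $n^2$ places where it might be. The proportion of clusters with at least $X$ sites is of order $1/X$, and the number of clusters falls by a factor $e$ in each window of length $\frac2\pi n^2L$. So the last detectable cluster disappears $\log L$ windows before the last cluster.

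### 1.1. Background

Our starting point is Rosen's proof [R] of tightness for the thick points of planar Brownian motion. It counts excursions across concentric annuli and confines the counts by a barrier, a method developed for cover times in [DPRZ1, BK, BRZ]. When times are measured by the square root of twice an excursion count, the thickest point in [R] is at $2L-\log L$ and the cover time is at $2L-\frac12\log L$. The time (1.2) is again at $2L-\log L$, for a different reason.

Mixing of lamplighter walks was first studied in [HJ]. On tori of dimension at least three, cutoff occurs at half the cover time [MP], and [DDMP] interpolates between the two behaviours. We know of no earlier result beyond first order in dimension two. Limit laws for cover times related to (1.1) are in [LS, DRZ].

Several ideas are borrowed.

- The second moment identity in Section 7 is from [MP].
- The representation of excursion counts by a Bessel process is used in [BRZ2].
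- The local limit in Lemma 2.2 is the random interlacement of [CPV].
- The $1/X$ tail of the cluster size has analogues for branching Brownian motion [CHL, MRR]. We derive it by comparing two lattices of different mesh.

We use (1.1), which is at present a preprint, as a black box. The other inputs are Lemma 2.3, standard potential theory, and the classical results of [AB] and [KMT].

### 1.2. Open problems

1. The constant $\theta$ is obtained as a limit. Does it have a closed form?
2. What are the window and the profile in dimensions three and higher?

### 1.3. Structure of the paper

Sections 2–5 take place in the plane. Section 2 introduces Poisson clouds of walks. Section 3 relates the size of a cluster to excursion counts, and Section 4 finds the tail of that size. Section 5 constructs $\theta$. We pass to the torus and prove Theorem 1.2 in Section 6, and prove Theorem 1.3 in Section 7. The barrier estimates are in the Appendix.

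### 1.4. Index of notation

| Notation | Defined in |
|---|---|
| $r_i$, $D_i$, $b$, $\lambda$, $j$, negligible, $\simeq$ | Section 2 |
| $\mathbf P_{J,y}$, $\mathbf P^0_{J,y}$, $\mathbf P^0_\infty$, $\zeta$ | Section 2 |
| $T_i$, $Y_i$, $B_i$ | Lemma A.1 |
| $\mu$, $c_b(E)$, $c(X)$ | Proposition 3.4 |
| rare, typical cell | Section 4 |
| $\Lambda_V$, rich, regular, $\theta_\ell$ | Section 5 |
| $\tau$, $\mathcal F$, $G$, $W$ | Section 6 |

## 2. Excursions and clouds

Let $\mathfrak a(x)=\frac2\pi(\log|x|+\gamma_0)+O(|x|^{-2})$ be the potential kernel of $\mathbb Z^2$. Put $r_i=e^{i-\gamma_0}$, $D_i(x)=\{v:|v-x|<r_i\}$ and $D_i=D_i(0)$. We call $i$ the *scale*. An *$(i,i')$-excursion about $x$* runs from an entrance to $D_i(x)$ until the next exit from $D_{i'}(x)$.

The Green's function satisfies $G_{D_i}(0,0)=\frac2\pi i+O(e^{-i})$. If $i'+1\le i\le i''$ and $|v|=r_i+O(1)$, then
$$P_v(\text{hit }D_{i'}\text{ before leaving }D_{i''})=\frac{i''-i}{i''-i'}+O(e^{-i'}).\tag{2.1}$$
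The same holds for hitting $0$, with $i'=0$ and error $O(e^{-i})$. See [La].

Throughout, $b$ is a large parameter, and
$$\lambda=b^3,\qquad j=b^{20}.$$
Estimates involving $b$ concern scales in $[\lambda/2,e^{\sqrt b}]$. A quantity is *negligible* if it is $O(e^{-cb})$. It remains negligible when multiplied by a fixed power of a scale. We write $A\simeq A'$ if $A/A'-1$ is negligible.

For two laws at scale $i$, the symbol $\simeq$ means that this holds for every event, up to an additive error $O(e^{-i^2})$. That error is always far smaller than the probabilities we estimate. We ignore rounding: when two scales must differ by a multiple of $b$, we change $b$ by a factor $1+o(1)$.

Given a family of paths, $U$ is the set of sites that they miss. The lamps $\eta$ are off on $U$ and are fair coins elsewhere. The *configuration* in a set $A$ consists of the lamps in $A$ and the unordered collection of maximal stretches of path in $A$, with their entrance and exit steps.

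The *cloud* $\mathbf P_{J,y}$ of *level* $y$ is defined as follows. Along each directed edge entering $D_J$, start an independent Poisson number of walks with mean $y^2/4\pi$, and stop them when they leave $D_J$. Each site then receives $y^2/\pi$ visits on average. By the last exit decomposition, the number of walks hitting a set $A$ is Poisson with mean
$$\frac{y^2}\pi\operatorname{cap}(A),\qquad \operatorname{cap}(A)=\sum_{v\in A}P_v(\text{leave }D_J\text{ before returning to }A).\tag{2.2}$$
We always have $y\le 3J$, and we write $\zeta=y-2J$. By (2.2),
$$\mathbf P_{J,y}(x\in U)\simeq e^{-y^2/2J},\qquad x\in D_{J-b}.\tag{2.3}$$
Let $\mathbf P^0_{J,y}=\mathbf P_{J,y}(\,\cdot\mid 0\in U)$. This is the Poisson process obtained by deleting the walks which hit $0$.

**Lemma 2.1.** *Erase the $(i,i+b)$-excursions about $x$, keeping their endpoints. Let $\mathcal G$ be the $\sigma$-field generated by what remains, and let $m$ be the number of these excursions.*

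*(a) Given $\mathcal G$ the excursions are independent. The part of each between its first and last visits to $D_{i-b}(x)$ has a law which, up to a factor $1+O(e^{-b/2})$, does not depend on its endpoints. In particular*
$$P(v\in U\mid\mathcal G)=\Big(\frac i{i+b}+O(e^{-b/2})\Big)^m,\qquad v\in D_{i-b}(x).\tag{2.4}$$

*(b) If $m\le i^3$, the conditional law of the configuration in $D_{i-2b}(x)$ is $\simeq$ that under $\mathbf P_{i,Y}$, translated by $x$. Here $Y^2=2b\,\Gamma_m$, and $\Gamma_m$ is a gamma variable of shape $m$.*

*(c) Under $\mathbf P_{J,y}$, for $x\in D_{J-2b}$, the law of the configuration in $D_{J-2b}(x)$ is $\simeq$ the translate of its law for $x=0$.*

**Proof.** Part (a) is the standard Harnack estimate for a thick annulus, see [La] and [DPRZ2, Section 2], combined with (2.1).

For (b), part (a) lets us forget the endpoints. By (2.1), each of the $m$ excursions contains a geometric number of $(i-b,i)$-excursions, with mean one, up to a factor $1+O(e^{-i/2})$ per excursion. A sum of $m$ such geometric variables is Poisson with mean $\Gamma_m$. Under $\mathbf P_{i,Y}$ the corresponding number is Poisson with mean $\simeq Y^2/2b$. There are more than $i^5$ of these excursions with probability at most $e^{-i^2}$. Now apply (a) to them.

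For (c), apply (a), with $b/2$ in place of $b$, to the $(J-\frac32b,J-b)$-excursions about $x$. The disc $D_J$ lies between two discs centred at $x$ whose radii have ratio $1+O(e^{-2b})$. By (2.1) and (2.2), the law of the number of these excursions is $\simeq$ its law for $x=0$. ∎

**Lemma 2.2.** *There is a Poisson process $\mathbf P^0_\infty$ of paths avoiding $0$, in which $O(g)$ paths meet $D_g$ on average, with the following property. If $1\le g\le J^{1/10}$ and $|\zeta|\le J^{2/3}$, the configurations in $D_g$ under $\mathbf P^0_{J,y}$ and $\mathbf P^0_\infty$ are at total variation distance $O(J^{-1/5})$.*

**Proof.** Take for $\mathbf P^0_\infty$ the random interlacement of level one [CPV]. In it, paths enter $A=D_g$ at $v$ with intensity $\pi\operatorname{hm}_A(v)\mathfrak a(v)$, where $\operatorname{hm}_A$ is harmonic measure. They continue as the $\mathfrak a$-transform of the walk.

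The probability of escaping from $v$ to $\partial D_J$ is $\frac\pi{2J}\operatorname{hm}_A(v)(1+O(g/J))$. The probability of avoiding $0$ until then is $\frac\pi{2J}\mathfrak a(v)(1+O(e^{-J}))$. By reversibility, the entrance intensities of the two processes agree up to a factor $1+O((g+|\zeta|)/J)$.

Until the exit from $D_J$, the two conditioned walks have laws within a factor $1+O(e^{-J})$. After that exit, the $\mathfrak a$-transform returns to $A$ with probability $O(g/J)$. The distance is therefore $O(g(g+|\zeta|)/J)$. ∎

We quote the following from [DPRZ2, Lemma 3.2].

**Lemma 2.3.** *On $\mathbb T_n$, let $\sigma_N$ be the number of steps needed to complete $N$ $(i,i+b)$-excursions about a given site, where $r_{i+b}\le n/2$. For $Ce^{-b}\le\delta\le\delta_0$ and any starting point,*
$$P\big(|\sigma_N-\tfrac2\pi n^2bN|>\delta\cdot\tfrac2\pi n^2bN\big)\le C\exp\big(-c\,\delta^2Nb/(L-i)\big).$$

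Suppose $L\le e^{\sqrt b}$ and $y\asymp L$. It follows that the number $m$ of such excursions completed by time $n^2y^2/\pi$ satisfies
$$P\big(|\sqrt{2bm}-y|>u\big)\le Ce^{-cu^2/(L-i)},\qquad 1\le u\le cL.\tag{2.5}$$

## 3. Upper and lower bounds for clusters

Lemma A.1 attaches to each scale $i\in\{J,J-b,\dots\}\cap[\lambda,J]$ a level $Y_i$. Inside $D_{i-2b}$ the cloud looks like a cloud of level $Y_i$. Under $\mathbf P^0_{J,y}$, the *height* $B_i=2i-Y_i$ is close to a Brownian bridge from $0$ to $-\zeta$. We show that the number of unvisited sites at scale $i$ is roughly $e^{2B_i}$.

**Lemma 3.1.** *For $\lambda\le i\le e^{\sqrt b}$, the probability $\mathbf P_{i,2i-b^2}(U\cap D_{i-2b}=\emptyset)$ is negligible.*

**Proof.** Put $i'=i-8b$ and $m_0=(2i'-C_1b)^2/2b$. Consider a torus with $L=i'+2b$, at time $n^2(2L-b)^2/\pi$. By (1.1) it is not covered, with probability at least $3/4$.

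Cover this torus by $Ce^{6b}$ discs $D_{i'-b}(x)$. If $C_1$ is large, (2.5) shows that with probability at least $3/4$ there are at least $m_0$ $(i',i'+b)$-excursions about every such $x$. By a union bound and Lemma 2.1(a), any $m_0$ or fewer such excursions, with arbitrary endpoints, fail to cover $D_{i'-b}(x)$ with probability at least $ce^{-6b}$.

In the plane, place $e^{8b}$ disjoint discs $D_{i'+b}(x)$ inside $D_{i-2b}$. By Lemmas 2.1(c) and A.1(iii), each has more than $m_0$ excursions with probability at most $Ce^{-cb^3}$. Given the paths outside all these excursions, the discs are independent. The probability in question is thus at most $Ce^{8b-cb^3}+(1-ce^{-6b})^{e^{8b}}$. ∎

**Lemma 3.2.** *Let $|\zeta|\le\sqrt J$. Under $\mathbf P^0_{J,y}$, outside a negligible event, the following hold for all $i$:*
$$|U\cap D_{i-2b}\setminus D_{i-4b}|\le e^{2B_i+\lambda},\tag{3.1}$$
$$|U\cap D_{i-2b}|\ge e^{2B_i-\lambda}\quad\text{if }B_i\ge\lambda.\tag{3.2}$$

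**Proof.** By Lemma A.1 we may work under $\mathbf P^0_{i,Y}$, with $Y=2i-B$ and $|B|\le2b\sqrt i$. Then $2i-Y^2/2i=2B+O(b^2)$.

For $x\in D_{i-2b}\setminus D_{i-4b}$ we have $G_{D_i}(0,x)=O(b)$. Hence $\operatorname{cap}(\{0,x\})=\pi/i+O(b/i^2)$, and $\mathbf P^0_{i,Y}(x\in U)=e^{-Y^2/2i+O(b)}$. Markov's inequality gives (3.1).

Deleting walks enlarges $U$, so it suffices to prove (3.2) under $\mathbf P_{i,Y}$. Add an independent cloud to raise the level to $2i-b^2$. Each site of $D_{i-2b}$ is missed by the added cloud with probability at most $e^{-2B+Cb^2}$. If (3.2) fails, the enlarged cloud therefore covers $D_{i-2b}$ with conditional probability at least $1/2$. Now use Lemma 3.1. ∎

**Corollary 3.3.** *Let $J\ge j^{10}$, $|\zeta|\le\sqrt J$ and $1\le X\le e^{\lambda/2}$.*

*(i) If $\zeta\ge j$, then $\mathbf P^0_{J,y}(U\cap D_{J-2b}\not\subset D_{J-10b})$ is negligible.*

*(ii) If $\zeta\le4j$, then up to a negligible term,*
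$$\mathbf E^0_{J,y}\Big[\frac X{\max(X,|U\cap D_{J-10b}|)}\Big]\le C\,\frac{\lambda j}J\,1_{\{\zeta\ge-4\lambda\}}.$$

**Proof.** In (i), Lemma A.1(ii) gives $B_i\le-\zeta/2$ for $i\ge J-10b$, and (3.1) applies. In (ii), the integrand is at most $e^{-\lambda/2}$ unless $|U\cap D_{J-10b}|\le e^\lambda$. By (3.2) this forces $B_i\le\lambda$ for $i\le J-8b$, and Lemma A.2(a) applies. ∎

Call $(J,y,Q)$ *admissible* if $j^{10}\le J\le e^{\sqrt b}$, $j\le\zeta\le\sqrt J$, and $Q$ is a square centred at $0$ with side between $r_{J-4b}$ and $r_{J-3b}$. Put
$$\mu=|Q|\,e^{-y^2/2J}.$$
Sites may carry *marks*, where the mark of $x$ is a translation covariant function of the configuration in $D_{j/2}(x)$. Marks may also use an independent, uniformly placed grid.

**Proposition 3.4.** *Let $1\le X\le e^{\lambda/2}$. Let $E$ be a translation invariant property of finite marked sets which implies having at least $X$ elements. There is a number $c_b(E)\le Cb\lambda/X$ such that for all admissible $(J,y,Q)$,*
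$$\mathbf P_{J,y}(U\cap Q\text{ has }E)=\frac{2\zeta}J\,\mu\,\Big(c_b(E)+O\Big(\frac1{bX}\Big)\Big).\tag{3.3}$$
*If $E$ implies having diameter greater than $r_j$, then $c_b(E)=0$.*

*If $E$ is the property of having at least $X$ elements, then $c_b(E)=c(X)+O(1/(bX))$, where $c(X)$ does not depend on $b$.*

**Proof.** Write
$$\mathbf P_{J,y}(U\cap Q\text{ has }E)=\frac1X\sum_{x\in Q}\mathbf E_{J,y}[F;\,x\in U],\qquad F=\frac{X\,1_{\{U\cap Q\text{ has }E\}}}{|U\cap Q|}\in[0,1].$$
The sites within $r_{J-5b}$ of $\partial Q$ are a negligible fraction of $Q$. For every other $x$ we have $D_{J-5b}(x)\subset Q\subset D_{J-2b}(x)$. By Lemma 2.1(c) and (2.3), we may move $x$ to the origin and compute under $\mathbf P^0_{J,y}$.

Define $F'$ like $F$, with $U\cap D_{j-3b}$ in place of $U\cap Q$, and set $F'=0$ if this set has more than $e^\lambda$ elements. Let
$$\mathcal A^-=\{B_i\le-\lambda\text{ for all }i\ge j\},\qquad\mathcal A^+=\{B_i\le\lambda\text{ for all }i\}.$$
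We work outside a negligible event. On $\mathcal A^-$, (3.1) gives $U\cap Q\subset D_{j-4b}$. If $|U\cap Q|\le e^\lambda$, then $\mathcal A^+$ holds, by (3.2) and because $B_i\le-\zeta/2$ for $i\ge J-10b$. Therefore
$$F'1_{\mathcal A^-}\le F\le F'1_{\mathcal A^-}+1_{\mathcal A^+\setminus\mathcal A^-}+e^{-\lambda/2}.$$
Lemma A.2(b),(c) now give (3.3), with $c_b(E)=\gamma(F')/X$. If $E$ forces diameter greater than $r_j$, then $F'=0$.

If $b\le b'\le\frac43b$, some triple is admissible for both parameters. So for the last property, $|c_b(E)-c_{b'}(E)|\le C/(bX)$. These errors are summable along a geometric sequence of values of $b$. ∎

## 4. The tail of the cluster size

In this section and the next, $z$ is large and
$$X=e^z,\quad b=z^2,\quad J=2j^{10}=2z^{400},\quad\zeta=j^2,\quad i=z/10,\quad b_1=(\log z)^3.$$
The square $Q$ has side $r_{J-7b/2}$. We write $\mathbf P=\mathbf P_{J,y}$ and $M=|U\cap Q|$. Since $J\le e^{\sqrt{b_1}}$, Lemmas 2.1, 3.2 and A.1 also apply with $b_1$ in place of $b$.

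Call an event *rare* if its probability is $o(\mu/(JX))$. Rare events do not affect (3.3).

Partition the lattice into square *cells* $V$ of side at most $e^{\sqrt z}$, possibly single sites. It is rare for $U$ to meet a cell which crosses $\partial Q$, so we treat $Q$ as a union of cells. Let $T_V$ be the number of $(i,i+b_1)$-excursions about the centre of $V$, and let $\mathcal G_V$ be the corresponding $\sigma$-field of Lemma 2.1. Call $V$ *typical* if $|\sqrt{2b_1T_V}-2i|\le i^{3/5}$.

**Lemma 4.1.** *Let $\xi_V$ be determined by the configuration in $V$, with $|\xi_V|\le|U\cap V|$. Outside a rare event,*
$$\Big|\sum_{V\subset Q}\xi_V-\sum_{V\subset Q\text{ typical}}\mathbf E[\xi_V\mid\mathcal G_V]\Big|\le X/z.$$

**Proof.** The variables $\xi_V-\mathbf E[\xi_V\mid\mathcal G_V]$ are orthogonal for cells more than $3r_{i+b_1}$ apart. Also $\mathbf E\xi_V^2\le|V|\,\mathbf E|U\cap V|$. So their sum has variance at most $Ce^{2(i+b_1)}\mu\le X^{1/4}\mu$. By Chebyshev's inequality, it is rare for the sum to exceed $X/2z$ in absolute value.

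Let $v$ be the centre of $V$. For $x\in V$, (2.4) gives $\mathbf P(x\in U\mid\mathcal G_V)\le2\mathbf P(v\in U\mid\mathcal G_V)+e^{-J^2}$. Given $v\in U$, Lemma A.1(ii) shows that $V$ is atypical with probability $O(e^{-cb_1})$. The atypical cells thus contribute $O(\mu e^{-cb_1})$ in mean. Markov's inequality finishes the proof. ∎

**Proposition 4.2.** *As $X\to\infty$, $Xc(X)\to\frac12$. In particular $c_1:=c(1)\in(0,\infty)$.*

**Proof.** Put $\mathsf g(X)=Xc(X)$. We first show that $\mathsf g$ is almost constant over long ranges, and then compute its average.

*Step 1: changing the mesh.* Let $|\alpha|\le z^{1/4}$. We compare $\mathbf P$ with $\mathbf P_{J+\alpha,y}$, and put primes on objects belonging to the latter. Let $[u]$ be the lattice point nearest to $u\in\mathbb R^2$. Let $Q'$ be the smallest centred square containing $[e^\alpha u]$ whenever $[u]\in Q$. Then
$$\mu'=(1+o(1))\,e^{4\alpha}\mu.\tag{4.1}$$

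By Lemma 2.1(a), we may replace the two clouds by the same Poisson number of walks. These start at fixed points on the circles of scales $J-b$ and $J+\alpha-b$, which correspond under dilation by $e^\alpha$.

By [KMT], couple each pair of walks to one Brownian motion. After rescaling the second walk, the two stay within distance $\Delta=CJ^2e^{|\alpha|}$ until both have left their discs, except with probability $O(e^{-J})$. With probability $1-O(e^{-J/2})$, no walk comes within $\Delta$ of its boundary and then returns to the circle on which it started. The exceptional events are rare, since $\mu\ge e^{-3\zeta}$.

Use single sites as cells. Let $T'_{x'}$ count the $(i+\alpha-\delta_1,\,i+\alpha+b_1+\delta_1)$-excursions about $x'$, where $\delta_1=e^{-z/20}$. This annulus has been thickened by much more than $\Delta$, so
$$T'_{[e^\alpha u]}\le T_{[u]}.$$
Let $\pi_x$ and $\pi'_{x'}$ be the conditional probabilities (2.4) of being unvisited. If $x=[u]$ is typical, then
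$$T_x\Big[\log\Big(1+\frac{b_1}i\Big)-\log\Big(1+\frac{b_1}{i+\alpha}\Big)\Big]=2\alpha+O(|\alpha|i^{-2/5})=2\alpha+o(1).$$
Hence $\pi'_{[e^\alpha u]}\ge(1-o(1))e^{2\alpha}\pi_{[u]}$. Integrating over $u$ yields
$$\sum_{x'\in Q'}\pi'_{x'}\ge(1-o(1))\,e^{4\alpha}\sum_{x\in Q\text{ typical}}\pi_x.$$

Apply Lemma 4.1 to $M$, and the Chebyshev bound from its proof to $M'$. For each fixed $\delta>0$, outside a rare event, $M\ge X$ implies $M'\ge(1-\delta)e^{4\alpha}X$. By (3.3) and (4.1),
$$e^{4\alpha}c\big((1-\delta)e^{4\alpha}X\big)\ge(1-o(1))\,c(X)-o(1/X).$$
Both signs of $\alpha$ are allowed. With $X_2=Xe^{z^{1/4}}$, we conclude that
$$\mathsf g(X'')\ge(1-2\delta)\,\mathsf g(X')-o(1)\qquad\text{uniformly in }X',X''\in[X,X_2].\tag{4.2}$$

*Step 2: the average.* Condition on $x\in U$, for $x\in Q$ at distance at least $r_{J-4b}$ from $\partial Q$. Lemma 3.2 with parameter $b_1$ gives $\log M=2\max B+O(b_1^3)$, outside an event of probability $O(e^{-cb_1})$. By Lemma A.2(d),
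$$\mathbf E[M;\,X\le M<X_2]=(1+o(1))\,\mu\,\frac{2\zeta}J\cdot\frac{z^{1/4}}2.$$
The left side equals $X\mathbf P(M\ge X)-X_2\mathbf P(M\ge X_2)+\int_X^{X_2}\mathbf P(M\ge x)\,dx$. By (3.3),
$$\mathsf g(X)-\mathsf g(X_2)+\int_X^{X_2}\mathsf g(x)\,\frac{dx}x=\big(\tfrac12+o(1)\big)z^{1/4}.$$
Together with (4.2), this gives $\mathsf g(X)\to\frac12$. Finally $c(1)\ge c(X)>0$ for large $X$. ∎

## 5. The information carried by a cluster

Let $z^{1/200}\le\ell\le z^{1/100}$ be an integer, and put $\varepsilon=\ell^{-1/7}$. Use cells of side $2^\ell$, with an independent uniform offset. Write $\mathsf u$ for the uniform law on lamps.

Let $V^\circ$ be the set of sites of $V$ at distance at least $2^\ell/\ell$ from $V^c$. Let $e_V$ list the entrance and exit steps of those stretches of path in $V$ which meet $V^\circ$. Given $e_V$ and everything outside these stretches, the stretches are independent, and their law $P_{e_V}$ depends only on $e_V$. Define
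$$\Lambda_V(\eta)=1\vee\max_{|e|\le\ell^{22}}E_e\Big[2^{|U\cap V^\circ|}\,1_{\{\eta=0\text{ on }U\cap V^\circ\}}\Big].$$
Each term in the maximum is a probability density with respect to $\mathsf u$. Counting the lists $e$ gives
$$\int\Lambda_V\,d\mathsf u\le e^{\ell^{24}}.\tag{5.1}$$

Call $V$ *rich* if $|e_V|\le\ell^{22}$ and $|U\cap V^\circ|\ge\max(e^{\ell^{1/4}},\log\Lambda_V(\eta))$. Give each $x\in U$ two marks.

- If $x\in V^\circ$ for a rich cell $V$, put $f_x=\log\Lambda_V(\eta)/|U\cap V^\circ|$ and $f'_x=0$.
- Otherwise put $f_x=0$ and $f'_x=1$.

Let $\theta_\ell=\mathbf E^0_\infty f_0\in[0,1]$. A marked set $A$ is *regular* if
$$\Big|\sum_{x\in A}f_x-\theta_\ell|A|\Big|\le\varepsilon|A|\qquad\text{and}\qquad\sum_{x\in A}f'_x\le\varepsilon|A|.$$

**Lemma 5.1.** *Let $h_x\in[0,1]$ be a mark determined by the configuration in the cell of $x$. Outside a rare event, $M\ge X$ implies*
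$$\Big|\sum_{x\in U\cap Q}h_x-M\,\mathbf E^0_\infty h_0\Big|\le Cz^{-1/5}M.\tag{5.2}$$
*Moreover, it is rare that $M\ge X$ and $U\cap Q$ is not regular.*

**Proof.** Let $\xi_V=\sum_{x\in U\cap V}(h_x-\mathbf E^0_\infty h_0)$, and let $V$ be typical. By (2.4), the probabilities $\mathbf P(x\in U\mid\mathcal G_V)$, $x\in V$, agree up to a factor $1+O(e^{-cb_1})$. Given $\mathcal G_V$ and $x\in U$, Lemma 2.1(b),(c) show that the configuration around $x$ is a mixture of the laws $\mathbf P^0_{i,Y}$. Here $|Y-2i|\le i^{2/3}$, except with probability $O(e^{-cb_1})$.

Summing over $x\in V$ averages over the offset of the grid. So Lemma 2.2 gives
$$|\mathbf E[\xi_V\mid\mathcal G_V]|\le Cz^{-1/5}\,\mathbf E\big[|U\cap V|\bigm|\mathcal G_V\big].$$
Applying Lemma 4.1 to $\xi_V$ and to $|U\cap V|$ proves (5.2).

For the last claim it suffices to show that $\mathbf E^0_\infty f'_0\le C\ell^{-1/6}$. First, for large $g$,
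$$\mathbf P^0_\infty\big(|U\cap D_g|\le e^{g^{1/3}}\big)\le Cg^{-1/6}.\tag{5.3}$$
Indeed, by Lemma 2.2 we may use the cloud of scale $g^{10}$ and level $2g^{10}$, with parameter $(10\log g)^2$ in place of $b$. By (3.2) the event then forces the height to stay below $g^{1/3}$ up to scale $g$. Lemma A.1(ii) and the reflection principle give (5.3).

The inner square $V^\circ$ of the cell of $0$ contains $D_{\ell/4}$ with probability $1-O(1/\ell)$. So (5.3) gives $|U\cap V^\circ|\ge e^{\ell^{1/4}}$ with probability $1-O(\ell^{-1/6})$.

Next, in the unconditioned cloud of scale $\ell^{10}$ and level $2\ell^{10}$, the mean of $|e_V|$ is at most $C\ell^{20}$ times the capacity of $V^\circ$ in $V$. That capacity is $O(\ell)$. Conditioning on $0\in U$ only deletes walks. Hence $\mathbf P^0_\infty(|e_V|>\ell^{22})=O(1/\ell)$.

Finally, given the paths and $|U\cap V^\circ|=m\ge e^{\ell^{1/4}}$, (5.1) shows that $\log\Lambda_V>m$ with probability at most $2^me^{\ell^{24}-m}$. ∎

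The next lemma holds both in the plane and on the torus. Let $\mathcal D$ be a union of at most $e^{2J}$ cells. Let $\mathcal H$ be generated by the lists $e_V$, $V\subset\mathcal D$, and by the paths outside the corresponding stretches.

**Lemma 5.2.** *Let $N\ge1$.*

*(a) Restrict to the event that $U\cap\mathcal D$ is regular and has at most $N$ sites. Given $\mathcal H$, the resulting sub-probability law of the lamps in $\mathcal D$ has $\mathsf u$-density at most $e^{(\theta_\ell+3\varepsilon)N}$. If we also condition on the paths in one cell, this bound is multiplied by at most $2^{4^\ell}$.*

*(b) There is a set $\mathcal S_N$ of lamp configurations in $\mathcal D$, with $\mathsf u(\mathcal S_N)\le e^{-(\theta_\ell-2\varepsilon)N}$, which contains $\eta$ whenever $U\cap\mathcal D$ is regular and has exactly $N$ sites.*

**Proof.** The set $R$ of rich cells has at most $Ne^{-\ell^{1/4}}$ elements. Since $e^{\ell^{1/4}}$ exceeds every power of $z$,
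$$\sum_{|R|\le Ne^{-\ell^{1/4}}}e^{\ell^{24}|R|}\le e^{\varepsilon N}.\tag{5.4}$$
Also $\sum_xf_x=\sum_{V\in R}\log\Lambda_V(\eta)$.

Given the paths, the lamps have density $2^{|U\cap\mathcal D|}1_{\{\eta=0\text{ on }U\cap\mathcal D\}}$. On the event in (a), with rich set $R$, this is at most
$$2^{\varepsilon N}\prod_{V\in R}2^{|U\cap V^\circ|}1_{\{\eta=0\text{ on }U\cap V^\circ\}}.$$
On the same event $|e_V|\le\ell^{22}$ for all $V\in R$, and $\prod_R\Lambda_V(\eta)\le e^{(\theta_\ell+\varepsilon)N}$. For fixed $R$ and $\eta$, these last conditions are $\mathcal H$-measurable. The cells are independent given $\mathcal H$, so the conditional expectation is at most $2^{\varepsilon N}e^{(\theta_\ell+\varepsilon)N}$. Summing over $R$ with (5.4) gives (a). For a cell on which we have conditioned, bound its factor by $2^{|V|}$ and use $\Lambda_V\ge1$.

For (b), let $\mathcal S_N$ be the set of $\eta$ such that $\prod_R\Lambda_V(\eta)\ge e^{(\theta_\ell-\varepsilon)N}$ for some $R$ as in (5.4). Use (5.1), (5.4) and Markov's inequality. ∎

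**Proposition 5.3.** *As $\ell\to\infty$, $\theta_\ell$ converges to some $\theta\in(0,1]$.*

**Proof.** *Convergence.* Let $\ell\le\ell'\le\ell^2$ and take $z=\ell^{200}$. By (3.3), Proposition 4.2 and Lemma 5.1, there is an $N\in[X,2X]$ such that the event
$$\mathcal E=\{M=N,\ U\cap Q\text{ is regular for both }\ell\text{ and }\ell'\}$$
has probability at least $e^{-J}$. Apply Lemma 5.2(a) to one of the two cell sizes and Lemma 5.2(b) to the other. This gives
$$e^{-J}\le\exp\big((-|\theta_\ell-\theta_{\ell'}|+5\varepsilon)N\big).$$
Since $J=o(\varepsilon N)$, we get $|\theta_\ell-\theta_{\ell'}|\le6\ell^{-1/7}$. These errors are summable along repeated squaring, so $\theta_\ell$ converges.

*Positivity.* Fix a large integer $K$ and subdivide the cells dyadically. Put $h_x=1$ if both of the following hold, and $h_x=0$ otherwise.

- The dyadic square of side $2^K$ containing $x$ lies in $U$.
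- For each $g\in[2^K,\ell]$, the dyadic square of side $2^g$ containing $x$ has at least $e^{g^{1/4}}$ unvisited sites.

Under $\mathbf P^0_\infty$, for $x=0$ and any offset, the first event has probability at least $e^{-CK}$, by Lemma 2.2. The second has probability at least $1/2$ when $K$ is large: apply (5.3) at scale $g/4$ for $g$ a power of two, and use monotonicity for the intermediate $g$. Both events are decreasing in the Poisson process of paths. By Harris' inequality, $\mathbf E^0_\infty h_0\ge2p$, where $p=e^{-CK}/4$.

Let $A=\{x\in U\cap Q:h_x=1\}$. By (5.2), we may add the requirement $|A|\ge pN$ to $\mathcal E$. The set $A$ is a union of dyadic squares of side $2^K$. It is determined by the tree of dyadic squares of side at least $2^K$ which meet it. The number of nodes of this tree is at most
$$2^K\,4^{-K}|A|+N\sum_{g\ge2^K}e^{-g^{1/4}}+2JNe^{-\ell^{1/4}}.$$
This is at most $|A|/100$ if $K$ is large, and then $\ell$ is large.

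There are at most $16^m$ such trees with $m$ nodes. So the $\mathsf u$-probability that the lamps are all off on some such set $A$ is at most
$$C\sum_{a\ge pN}16^{a/100}2^{-a}\le Ce^{-pN/2}.$$
Lemma 5.2(a) now gives $e^{-J}\le Ce^{(\theta_\ell+3\varepsilon-p/2)N}$. Hence $\theta\ge p/2$. ∎

## 6. From the plane to the torus

Put
$$k=L^{1/10},\qquad z=\log L,\qquad b=z^2,\qquad J=L-k,\qquad J^+=J+6b.$$
The scale $J$ now differs from that of Section 4, but $b$ is the same. We treat two cases together:
$$t=t_n(s),\ \ X=xL;\qquad\text{or}\qquad t=t_n(s+\log L+u),\ \ X=1.$$
Here $s$, $u$ and $x>0$ are fixed.

### 6.1. A clock and a grid

Let $H_v$ be the hitting time of $v$. From the uniform start $\varpi$, we have $P_\varpi(H_v>t)\le\exp(-t/(E_\varpi H_v+Cn^2))$, by [AB]. Also $E_\varpi H_v=\frac2\pi n^2(L+O(1))$, and the density of $H_v$ is nonincreasing. After time $Cn^2$, the law of our walk is at most $2\varpi$. Therefore
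$$P(H_v>t-n^2)\le\frac{CXL}{n^2},\qquad P(t-2n^2L^{-4}<H_v\le t)\le\frac{CXL^{-3}}{n^2}.\tag{6.1}$$

Draw vertical *clock lines*, one of them through the origin, with spacings $w$ or $w+1$, where $w\asymp ne^{-k/4}$. The walk passes from one clock line to a neighbouring one in mean time $2w^2(1+O(1/w))$, with exponential tails at that scale. Let $t_1=t-n^2L^{-4}$, and let $\tau$ be the time of passage number $\lfloor t_1/2w^2\rfloor$. By Bernstein's inequality,
$$P(|\tau-t_1|>n^2L^{-10})\le n^{-10}.\tag{6.2}$$
By (6.1), $P(U_\tau\ne U_t)\to0$. From now on $U=U_\tau$.

Add vertical and horizontal lines which cut the torus into *blocks* with sides between $r_{J+2b}$ and $2r_{J+2b}$. Let $\mathcal F$ be generated by the sequence of steps, up to time $\tau$, that have an endpoint on some line. Given $\mathcal F$, the configurations in different blocks are independent.

Discard the blocks within distance $ne^{-k/3}$ of a clock line. Tile each remaining block by squares $Q$ of side $r_{J-3b}$. Keep a square, with centre $q$, only if $D_{J+b}(q)$ lies inside its block. Give each retained square its own cells, with an independent uniform offset and $\ell=\lfloor z^{1/100}\rfloor$.

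Let $G$ be the set of sites lying in a retained square, at distance at least $r_{J-4b}$ from its complement. Then $|G^c|\le Ce^{-b}n^2$, so by (6.1)
$$E|U\setminus G|\to0.\tag{6.3}$$

For a site $q$ in a remaining block and a scale $i\in[J,J+k/2]$, let $m$ be the number of $(i,i+b)$-excursions about $q$ before $\tau$. Put
$$\zeta(q,i)=\sqrt{2bm}-2i.$$
These excursions avoid the clock lines, so Lemma 2.1 applies to the walk stopped at $\tau$. We will use the following consequence of parts (b) and (c).

(∗) *Suppose $|\zeta(q,i)|\le k^2$ and $v\in D_{i-3b}(q)$. Given $\mathcal G$ and $v\in U$, the configuration around $v$ is $\simeq$ a mixture of the laws $\mathbf P^0_{i,Y}$. In this mixture $Y-2i=\zeta(q,i)+O(b^2)$, outside a negligible event.*

**Lemma 6.1.** *For $i\in\{J,J^+\}$ and $v\in D_{i-b}(q)$,*
$$P\big(v\in U,\ |\zeta(q,i)|>k^2/2\big)\le\frac{e^{-b}}{n^2},\qquad P\big(v\in U,\ |\zeta(q,i)|\le3j\big)\le\frac{Cj}{\sqrt k}\cdot\frac{XL}{n^2}.$$

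**Proof.** We prove the first bound for every $i\in[J,J+k/2]$. By (2.5) and (6.2), $P(\zeta(q,i)<-a)\le Ce^{-ca^2/k}+n^{-10}$ for $k^2/2\le a\le cL$. By (2.4),
$$n^2P(v\in U\mid\mathcal G)\le\exp(2k-2\zeta(q,i)+Cb).$$
The left side is also at most $n^2$. Summing over the values of $\zeta(q,i)$ gives the first bound.

For the second bound, (2.4) lets us take $v=q$. Apply the first bound and (∗) at scale $J+k/2$. By Lemma A.1(ii), $\zeta(q,i)$ is then within $O(b^2)$ of a variable whose density is at most $C/\sqrt k$, outside a negligible event. Now use (6.1). ∎

### 6.2. Poisson approximation

For a retained square $Q$, let $m_Q$, $\zeta_Q$ and $\mathcal G_Q$ refer to its centre and the scale $J$. Define
$$W=\sum_Q\frac{2\zeta_Q}J\,|Q|\,(1+b/J)^{-m_Q}\,1_{\{2j\le\zeta_Q\le k^2\}}.$$

**Proposition 6.2.** *Let $E$ be as in Proposition 3.4. Then*
$$P(\text{no }U\cap Q\text{ has }E)=E\exp\Big(-\big(c_b(E)+O(\tfrac1{bX})\big)W\Big)+o(1).$$
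*Moreover, with probability tending to one, every block with at least $X$ unvisited sites has all of them in a single retained square.*

**Proof.** For a remaining block $\mathsf V$, let $\mathcal B_{\mathsf V}$ be the event that $U\cap\mathsf V$ is not contained in a single retained square. Let
$$N_{\mathsf V}=1_{\{|U\cap\mathsf V|\ge X\}}+\sum_{Q\subset\mathsf V}1_{\{|U\cap Q|\ge X\}}.$$
We claim that
$$\sum_{\mathsf V}E[N_{\mathsf V};\mathcal B_{\mathsf V}]\to0.\tag{6.4}$$

Share each indicator equally among the unvisited sites of the corresponding set. By (6.3), the sites outside $G$ contribute $o(1)$. A site $v\in U\cap G$ receives at most $2/\max(X,|U\cap D_{J-4b}(v)|)$. On $\mathcal B_{\mathsf V}$, the block also has an unvisited site outside $D_{J-4b}(v)$.

Apply (∗) at the centre $q$ of $\mathsf V$, with scale $J^+$. Note that $J-4b=J^+-10b$.

- If $2j\le\zeta(q,J^+)\le k^2$, the contribution is negligible by Corollary 3.3(i).
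- If $|\zeta(q,J^+)|>k^2$, it is negligible by Lemma 6.1.
- Otherwise, Corollary 3.3(ii) and Lemma 6.1 bound the total contribution, up to a negligible term, by
$$C\,n^2\cdot\frac{\lambda j}{XJ}\cdot\frac j{\sqrt k}\cdot\frac{XL}{n^2}\longrightarrow0.\tag{6.5}$$

This proves (6.4), and with (6.3) the second assertion.

Let $I_Q$ be the indicator that $U\cap Q$ has $E$, and let $p_Q=E[I_Q\mid\mathcal G_Q]$. Write $p_Q=p'_Q+p''_Q$, where $p'_Q=p_Q1_{\{2j\le\zeta_Q\le k^2\}}$. The computation (6.5), at scale $J$, gives $\sum_QEp''_Q\to0$.

We have $Ee^{-b\Gamma_m/J}=(1+b/J)^{-m}$. So Lemma 2.1(b) and (3.3) give
$$\sum_Qp'_Q=\big(c_b(E)+O(1/(bX))\big)W.\tag{6.6}$$
Also $p'_Q\le|Q|\max_{v\in Q}P(v\in U\mid\mathcal G_Q)\le e^{-j}$.

Put $p_{\mathsf V}=\sum_{Q\subset\mathsf V}p_Q$, and define $p'_{\mathsf V}$ and $p''_{\mathsf V}$ similarly. The variable $p_{\mathsf V}$ is determined by the paths in $\mathsf V$, and $\mathcal F\subset\mathcal G_Q$. Hence
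$$\Big|E\Big[\prod_{Q\subset\mathsf V}(1-I_Q)-e^{-p_{\mathsf V}}\Bigm|\mathcal F\Big]\Big|\le E\big[N_{\mathsf V}1_{\mathcal B_{\mathsf V}}+C(p'_{\mathsf V})^2+Cp''_{\mathsf V}\bigm|\mathcal F\big].$$
A block contains at most $e^{11b}$ squares, so $\sum_{\mathsf V}E(p'_{\mathsf V})^2\le Ce^{11b-j}L^2\to0$. The expectations of the right sides therefore sum to $o(1)$. The blocks are independent given $\mathcal F$, so
$$E\prod_Q(1-I_Q)=E\exp\Big(-\sum_Qp_Q\Big)+o(1).$$
Now use (6.6). ∎

### 6.3. Proof of Theorem 1.2

Let $W$ refer to the time $t_n(s)$, and $W'$ to the time $t_n(s+\log L+u)$.

Apply Lemma 2.3, with $\delta=L^{-1/10}$, to the interval between these times. There are at most $e^{3k}$ squares. So with probability tending to one, every $m_Q$ increases by $(1+O(\delta))L(\log L+u)/b$. This multiplies $(1+b/J)^{-m_Q}$ by $(1+o(1))e^{-u}/L$, and changes $\zeta_Q$ by $O(\log L)=o(j)$.

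By Lemma 6.1, the terms with $\zeta_Q\le3j$ or $\zeta_Q>k^2/2$ contribute $o(1)$ to the means of $W/L$ and $W'$. Hence
$$W'=(1+o(1))\,e^{-u}\,W/L+o_P(1).$$

Now apply Proposition 6.2 with $X=1$, together with (6.3) and (1.1). For every $u$,
$$E\exp(-c_1e^{-u}W/L)\longrightarrow E\exp(-\kappa Ze^{-s-u}).$$
By convergence of Laplace transforms,
$$W/L\Longrightarrow\kappa Ze^{-s}/c_1.\tag{6.7}$$
Propositions 4.2 and 6.2 then give
$$P\Big(\max_Q|U\cap Q|<xL\Big)\longrightarrow E\exp\Big(-\frac{\kappa Ze^{-s}}{2c_1x}\Big).\tag{6.8}$$

The property of having at least $xL$ sites and diameter greater than $r_j$ has $c_b=0$. By (6.7) and Proposition 6.2, with probability tending to one no square has it. Since $r_j\le\sqrt n\le r_{J-4b}/2$, (6.3) shows that the events $\{\max_Q|U\cap Q|<xL\}$ and $\{M_n(t_n(s))<xL\}$ differ with probability $o(1)$. ∎

## 7. From unvisited sites to lamps

We prove Theorem 1.3. Let $t=t_n(s)$ and fix $\delta\in(0,1)$.

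Consider the property of having at least $L$ sites and not being regular. By Lemma 5.1 and (3.3), it has $c_b=o(1/L)$. Combining this with Proposition 6.2, (6.7) and the last paragraph of Section 6, the following holds with probability tending to one.

(†) *We have $U\subset G$. In every block with at least $L$ unvisited sites, these sites lie in one square and form a regular set of diameter at most $r_j$.*

We now fix the offsets of the cells. For $x\in G$, let $\mathcal D_x$ be the union of the cells which meet $D_{j+1}(x)$.

### 7.1. The lower bound

Let $\mathcal S$ be the union of the sets $\mathcal S_N$ of Lemma 5.2(b), over all $\mathcal D_x$ and all $N\ge(2+\delta)L/\theta$. Since $\theta_\ell\to\theta>0$,
$$\mathsf u(\mathcal S)\le n^2\cdot n^{-2-\delta+o(1)}\to0.$$
Suppose that (†) holds, that $U_t=U$, and that some square has at least $(2+\delta)L/\theta$ unvisited sites. Then $\eta_t\in\mathcal S$. Therefore
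$$d_n(t)\ge P\Big(\max_Q|U\cap Q|\ge(2+\delta)L/\theta\Big)-o(1).\tag{7.1}$$

### 7.2. The upper bound

Call a block *fine* if its unvisited sites lie in $G$, each of its squares has $\zeta_Q\ge-k^2$, and one of the following holds.

- *Small case:* it has fewer than $L$ unvisited sites.
- *Medium case:* it has between $L$ and $(2-\delta)L/\theta$ unvisited sites, and they form a regular set of diameter at most $r_j$.

Let $\mathcal K$ be the event that all blocks are fine and all sites on the lines are visited. By (2.5) and (†),
$$P(\mathcal K)\ge P\Big(\max_Q|U\cap Q|<(2-\delta)L/\theta\Big)-o(1).\tag{7.2}$$
By (2.4), for $x\in Q$,
$$P(x\in U,\ \zeta_Q\ge-k^2\mid\mathcal F)\le n^{-2+o(1)}.\tag{7.3}$$

Fix a block $\mathsf V$ and condition on $\mathcal F$. Restricted to the event that $\mathsf V$ is fine, the law of its lamps has a $\mathsf u$-density $\rho=\rho_0+\sum_x\rho_x$. Here $\rho_0$ comes from the small case. The term $\rho_x$ comes from the medium case in which $x$ is the lexicographically first unvisited site. We bound the variances of these densities under $\mathsf u$.

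Let $A,A'$ be conditionally independent copies of $U\cap\mathsf V$. As in [MP],
$$\operatorname{Var}_{\mathsf u}(\rho_0)=E\big[2^{|A\cap A'|}-1;\ \text{both fine and small}\bigm|\mathcal F\big].$$
By (7.3), this is at most $2^L\,L\,n^{-2+o(1)}\le n^{-1}$.

For $\rho_x$, apply Lemma 5.2(a) to $\mathcal D_x$, conditioning also on the paths in the cell of $x$. The event in (7.3) is measurable with respect to this conditioning. Since $4^\ell=o(L)$,
$$\|\rho_x\|_\infty\le n^{-2+o(1)}\;2^{4^\ell}\exp\big((\theta_\ell+3\varepsilon)(2-\delta)L/\theta\big)=n^{-\delta+o(1)}.$$
The function $\rho_x$ depends only on the lamps in $\mathcal D_x$, and $\sum_x\int\rho_x\,d\mathsf u\le1$. Since $r_j=n^{o(1)}$,
$$\operatorname{Var}_{\mathsf u}\Big(\sum_x\rho_x\Big)\le Cr_j^2\max_x\|\rho_x\|_\infty\le n^{-\delta+o(1)}.$$

So $\rho$ is within $n^{-\delta/2+o(1)}$ of a constant in $L^1(\mathsf u)$. There are $n^{o(1)}$ blocks, and they are independent given $\mathcal F$. Thus, given $\mathcal F$, the law of all the lamps at time $\tau$, restricted to $\mathcal K$, is within $o(1)$ of $P(\mathcal K\mid\mathcal F)\,\mathsf u$ in total variation.

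It remains to include the position. The heat kernel $P_v$ at time $v$ satisfies $\|P_v-P_{v'}\|_{TV}\le C|v-v'|/\min(v,v')$. By (6.1) and (6.2), the law of $(\eta_t,S_t)$ is therefore within $o(1)$ of the law of $(\eta_\tau,\tilde S)$. Here $\tilde S$ is sampled from $P_{t-t_1}(S_\tau,\cdot)$, independently of everything else given $S_\tau$.

The position $S_\tau$ is $\mathcal F$-measurable. So the law of $(\eta_\tau,\tilde S)$, restricted to $\mathcal K$, is within $o(1)$ of $\mathsf u\otimes\nu$, where $\nu=P(\tilde S\in\cdot\,;\mathcal K)$. The measure $\nu$ has mass $P(\mathcal K)$. It is dominated by the law of $\tilde S$, which is within $o(1)$ of uniform because $t\gg n^2$. Hence
$$d_n(t)\le1-P(\mathcal K)+o(1).\tag{7.4}$$

The limit in (6.8) is continuous in $x$. Letting $\delta\to0$ in (7.1), (7.2) and (7.4) proves Theorem 1.3, and with it Theorem 1.1. ∎

## Appendix: Barrier estimates

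Let $J\le y\le3J$, and let $i$ range over $\{J,J-b,\dots\}\cap[\lambda,J]$. Let $T_i$ be the number of $(i-b,i)$-excursions about $0$. Write $\varphi_h$ for the centred Gaussian density of variance $h$. Let $\beta$ be a Brownian bridge on $[0,J]$ from $0$ to $-\zeta$.

**Lemma A.1.** *On an extension of the probability space there are levels $Y_i$, with $Y_J=y$, such that the following hold. Put $B_i=2i-Y_i$ and $B_0=0$.*

*(i) Fix $i'$. Under $\mathbf P^0_{J,y}$, the joint law of $(Y_i)_{i\ge i'}$ and the configuration in $D_{i'-2b}$ is $\simeq$ one in which that configuration has conditional law $\mathbf P^0_{i',Y_{i'}}$.*

*(ii) Under $\mathbf P^0_{J,y}$, outside a negligible event, $|\sqrt{2bT_i}-Y_i|\le b^2$ for all $i$, and*
$$|B_i-B_{i''}+(i-i'')\zeta/J|\le b\sqrt{i-i''}\qquad\text{for all }0\le i''<i.\tag{A.1}$$
*On paths satisfying (A.1), the law of $(B_i)_{i\ge i'}$ agrees with that of $(\beta_i)_{i\ge i'}$ up to a factor $1+O(b/\sqrt{i'})$.*

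*(iii) For $J-10b\le i\le J$, even if $i<\lambda$, and $0\le u\le J$,*
$$\mathbf P_{J,y}\big(\sqrt{2bT_i}\ge y+u\big)\le Ce^{-cu^2/b}.$$

**Proof.** Record the successive visits of each walk to the circles of scales $J,J-b,\dots$. By (2.1), these form a simple symmetric walk on the scales, up to a factor $1+O(e^{-\lambda/3})$ per move. More than $J^5$ moves occur with probability at most $e^{-J^2}$. So the law of $(T_i)$ is $\simeq$ that of a critical geometric Galton–Watson process started from a Poisson variable of mean $y^2/2b$.

That process can be generated by taking $T_i$ Poisson with mean $Y_i^2/2b$, and then $Y_{i-b}^2=2b\,\Gamma_{T_i}$. For the cloud, sample each $Y_i$ from its conditional law given $(T_{i+b},T_i)$ in this scheme.

Summing the Poisson–gamma series shows that $Y$ is the Bessel process of dimension zero. Over a time $h$ it has an atom of mass $e^{-y^2/2h}$ at $0$, and density
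$$\sqrt{y/x}\;\varphi_h(x-y)\,\vartheta(xy/h),\qquad\vartheta(v)=\sqrt{2\pi v}\,e^{-v}I_1(v).$$
Here $0\le1-\vartheta(v)\le\min(1,C/v)$. Together with Poisson tail bounds, this gives (iii).

By Lemma 2.1(a), given $(Y_i)_{i\ge i'}$ the configuration in $D_{i'-2b}$ is $\simeq$ that of a cloud of level $Y_{i'}$. Conditioning on $0\in U$ gives (i). It also multiplies the law of the levels by $\simeq\exp(y^2/2J-Y_{i'}^2/2i')$. The density of $(B_i)_{i\ge i'}$ with respect to $(\beta_i)_{i\ge i'}$ is therefore
$$\simeq\sqrt{\frac{y/J}{Y_{i'}/i'}}\ \prod_{i>i'}\vartheta(Y_iY_{i-b}/b).$$
On (A.1) this is $1+O(b/\sqrt{i'})$.

The density is always at most $C\sqrt{i'/Y_{i'}}$, and the atom $\{Y_{i'}=0\}$ has conditional mass $O(e^{-i'/2})$. Gaussian tail bounds and Hölder's inequality then show that (A.1) fails with negligible probability. The bound on $T_i$ is a Poisson tail estimate. ∎

**Lemma A.2.** *Work under $\mathbf P^0_{J,y}$, with $J\ge j^{10}$ and $|\zeta|\le\sqrt J$. Let $\mathcal A^\pm$ be as in the proof of Proposition 3.4.*

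*(a) The probability that $B_i\le\lambda$ for all $i\le J-8b$ is at most $C\lambda(\zeta+4\lambda)_+/J$, plus a negligible term.*

*(b) If $\zeta\ge j$, then $\mathbf P^0_{J,y}(\mathcal A^+\setminus\mathcal A^-)\le C\zeta/(bJ)$.*

*(c) Let $\zeta\ge j$. Let $F\in[0,1]$ be determined by the configuration in $D_{j-2b}$, and vanish when $|U\cap D_{j-3b}|>e^\lambda$. Then*
$$\mathbf E^0_{J,y}[F;\mathcal A^-]=\frac{2\zeta}J\Big(\gamma(F)+O\Big(\frac1b\Big)\Big),\qquad\gamma(F)=\int_0^{b\sqrt j}v\;\mathbf E^0_{j,2j+v}[F]\,\varphi_j(v)\,dv\le Cb\lambda.$$

*(d) If $\zeta\ge j$, $\lambda\le h_1\le h_2\le\sqrt\zeta$ and $(h_2-h_1)/\lambda\to\infty$, then*
$$\mathbf P^0_{J,y}(h_1\le\max B\le h_2)=(1+o(1))\,\frac{2\zeta}J\,(h_2-h_1).$$

**Proof.** By Lemma A.1(ii) we may replace $B$ by $\beta$. Outside a negligible event, $\beta$ oscillates by at most $\lambda$ on $[0,\lambda+b]$ and on every interval of length $10b$. So we may pass to continuous time at the cost of moving each barrier by $\lambda$. For $h\ge\max(0,-\zeta)$, the reflection principle gives
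$$P(\max\beta\le h)=1-e^{-2h(h+\zeta)/J}.$$
This proves (a) and (d).

For (b) and (c), we may assume $\beta_j=-v$ with $|v|\le2b\sqrt j$. For $|h|\le2\lambda$,
$$P\Big(\max_{[j,J]}\beta\le h\Bigm|\beta_j=-v\Big)=1-\exp\Big(-\frac{2(h+v)_+(h+\zeta)}{J-j}\Big)=\frac{2\zeta}J\big(v_++O(\lambda)\big).\tag{A.2}$$
The last step uses $j\le\zeta\le\sqrt J$ and $J\ge j^{10}$.

The probability that $\beta\le2\lambda$ on $[0,j-b]$ is $O(\lambda/\sqrt j)$. By (A.2), given $\beta_j$, the maximum over $[j,J]$ lies in $[-2\lambda,2\lambda]$ with probability $O(\lambda\zeta/J)$. Since $\lambda^2/\sqrt j=b^{-4}$, this proves (b).

For (c), use Lemma A.1(i) with $i'=j$. The law of the heights above scale $j$ is that of $\beta$ up to a factor $1+O(b/\sqrt j)$. The density of $v$ is $\varphi_j(v)(1+O(1/j))$. By (A.2), up to a negligible term,
$$\mathbf E^0_{J,y}[F;\mathcal A^-]=\frac{2\zeta}J\Big(\gamma(F)+O\big(\lambda\,\mathbf E^0_{J,y}F\big)\Big).$$
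By (3.2), $F\ne0$ forces $B_i\le\lambda$ for $i\le j-b$, outside a negligible event. Hence $\mathbf E^0_{J,y}F=O(\lambda/\sqrt j)$. This gives both the error term and the bound on $\gamma(F)$. ∎

## References

[AB] D. Aldous and M. Brown, Inequalities for rare events in time-reversible Markov chains I, in *Stochastic Inequalities*, IMS Lecture Notes 22 (1992).

[BK] D. Belius and N. Kistler, The subleading order of two dimensional cover times, *Probab. Theory Related Fields* 167 (2017).

[BRZ] D. Belius, J. Rosen and O. Zeitouni, Tightness for the cover time of the two dimensional sphere, *Probab. Theory Related Fields* 176 (2020).

[BRZ2] D. Belius, J. Rosen and O. Zeitouni, Barrier estimates for a critical Galton–Watson process and the cover time of the binary tree, *Ann. Inst. H. Poincaré Probab. Statist.* 55 (2019).

[CHL] A. Cortines, L. Hartung and O. Louidor, The structure of extreme level sets in branching Brownian motion, *Ann. Probab.* 47 (2019).

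[CPV] F. Comets, S. Popov and M. Vachkovskaia, Two-dimensional random interlacements and late points for random walks, *Comm. Math. Phys.* 343 (2016).

[DDMP] A. Dembo, J. Ding, J. Miller and Y. Peres, Cut-off for lamplighter chains on tori: dimension interpolation and phase transition, *Probab. Theory Related Fields* 173 (2019).

[DPRZ1] A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, Cover times for Brownian motion and random walks in two dimensions, *Ann. of Math.* 160 (2004).

[DPRZ2] A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, Late points for random walks in two dimensions, *Ann. Probab.* 34 (2006).

[DRZ] A. Dembo, J. Rosen and O. Zeitouni, Limit law for Brownian cover time of the two dimensional torus, arXiv:2610.03555.

[HJ] O. Häggström and J. Jonasson, Rates of convergence for lamplighter processes, *Stochastic Process. Appl.* 67 (1997).

[KMT] J. Komlós, P. Major and G. Tusnády, An approximation of partial sums of independent RV's, and the sample DF. I, *Z. Wahrsch. Verw. Gebiete* 32 (1975).

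[La] G. Lawler, *Intersections of Random Walks*, Birkhäuser, 1991.

[LS] O. Louidor and S. Saglietti, A limit in law for the cover time and last visited vertex of wired planar domains, arXiv:2602.21277.

[MP] J. Miller and Y. Peres, Uniformity of the uncovered set of random walk and cutoff for lamplighter chains, *Ann. Probab.* 40 (2012).

[MRR] L. Mytnik, J.-M. Roquejoffre and L. Ryzhik, Fisher-KPP equation with small data and the extremal process of branching Brownian motion, *Adv. Math.* 396 (2022).

[PR] Y. Peres and D. Revelle, Mixing times for random walks on finite lamplighter groups, *Electron. J. Probab.* 9 (2004).

[R] J. Rosen, Tightness for thick points in two dimensions, arXiv:2203.14394.

[Z] Y. Zhou, A limit law for the cover time of the two-dimensional discrete torus, arXiv:2610.01852.
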